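\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{situation}[thm]{Situation}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Tr}{Tr}
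\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Cor}{Cor}

\title[Integral points on toric Kummer varieties]{Integral points on twisted Cayley cubics and toric Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the quotient by $-1$ of a $2$-covering of an algebraic torus with large Galois action. We prove unconditionally that the Brauer--Manin obstruction and a non-compactness condition decide whether the integral points of $X$ are Zariski dense. In dimension $2$ we deduce an exact criterion for the solubility in integers of twists of the cubic equation $x^2+y^2+z^2-xyz=4$. These give log K3 surfaces that contain no conic defined over $\Q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a number field and let $S$ be a finite set of places containing the archimedean ones. For a system of polynomial equations to have an $S$-integral solution, it must have a family of local solutions, integral outside $S$, which is orthogonal to the Brauer group. This is the integral Brauer--Manin condition of Colliot-Th\'el\`ene and Xu \cite{CTX09}. Definite quadratic forms show that one must also ask for some non-compactness at $S$.

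\begin{question}\label{q}
For which varieties do these conditions guarantee the existence of $S$-integral points?
\end{question}

Positive answers are known for many homogeneous spaces \cite{CTX09}, including torsors under tori \cite{Har08}. For log K3 surfaces, such as affine cubic surfaces with a triangle at infinity, the question was raised in \cite{Har17} and \cite{CTWX20}. Harpaz \cite{Har17} showed that the conditions are not always sufficient, so the problem is to find classes for which they are.

The obstruction has been computed on several families of affine cubic surfaces \cite{CTW12,CTWX20,LM21,LMU}, and Ghosh and Sarnak \cite{GS22} proved the integral Hasse principle for almost all Markoff surfaces. The closest earlier work on individual surfaces is that of Harpaz \cite{Har19a}, continued by Uppal \cite{Upp}. Harpaz replaced elliptic curves by one-dimensional tori in Swinnerton-Dyer's method, and obtained sufficient conditions for integral points on certain pencils of affine conics.

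We answer Question~\ref{q} for a class of varieties, of unbounded dimension, on which we use no such pencil. They are the toric counterparts of the Kummer varieties whose rational points were studied in \cite{SSD05,HS16,Har19b,Mor}, assuming the finiteness of Tate--Shafarevich groups.

\begin{situation}\label{sit}
Let $T$ be a $k$-torus of dimension $n\geq2$, written additively, with splitting field $L$. Put $G=\Gal(L/k)$, $M=T[2]$ and $M^\vee=\Hom(M,\F_2)$. Assume that
\begin{itemize}
\item[(a)] $M$ is a simple $G$-module and $\End_G(M)=\F_2$;
\item[(b)] some element of $G$ fixes no non-zero vector of $M$;
\item[(c)] $H^1(G,M)=H^1(G,M^\vee)=0$;
\item[(d)] $\sqrt{-1}\notin L$.
\end{itemize}
Let $\alpha\in H^1(k,M)$ and let $Y\to T$ be the corresponding $2$-covering. The map $-1$ induces an involution $\iota$ of $Y$. Let $X=Y/\iota$, let $X^\circ$ be its smooth locus, and let $\tilde X\to X$ be the resolution obtained by blowing up the $2^n$ singular points.
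\end{situation}

A point of $X(k_v)$ is \emph{integral} if every character of $T$ takes unit values on its lifts to $Y(\bar k_v)=T(\bar k_v)$. A point of $X(k)$ is \emph{$S$-integral} if it is integral at all $v\notin S$. Each point of $X^\circ(k_v)$ lifts to a unique quadratic twist $Y^\chi$ over $k_v$. We call the point \emph{unbounded} if $Y^\chi(k_v)$ is not compact.

\begin{thm}\label{t1}
In Situation~\ref{sit}, the following are equivalent.
\begin{enumerate}
\item The $S$-integral points are Zariski dense in $X$.
\item There is a point $(P_v)\in\prod_vX^\circ(k_v)$ which is integral at every $v\notin S$, unbounded at some $v\in S$, and orthogonal to $\Br_1(\tilde X)$.
\end{enumerate}
\end{thm}

For surfaces over $\Q$ we make the criterion explicit.

\begin{thm}\label{t2}
Let $K$ be a cubic field of discriminant $D_K$, where neither $D_K$ nor $-D_K$ is a square. Let $\fa$ be a fractional ideal with $\fa^2=(\alpha)$, where $\alpha\in K$ has positive norm and is not a square. Then the equation
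\begin{equation}\label{eq:cubic}
\Tr_{K/\Q}(z^2/\alpha)-\Nm_{K/\Q}(z)/\Nm(\fa)=4
\end{equation}
is soluble in $\fa\otimes\R$ and in $\fa\otimes\Z_p$ for every prime $p$. It has no solution $z\in\fa$ if and only if both of the following hold:
\begin{itemize}
\item[(i)] $\alpha$ is a square in $K\otimes\R$, and in $K\otimes\Q_p$ for all $p\mid2D_K$;
\item[(ii)] the Artin symbol of $\fa$ in $K(\sqrt\alpha)/K$, an extension which is unramified by \textup{(i)}, is non-trivial.
\end{itemize}
In every other case the solutions $z\in\fa$ are Zariski dense.
\end{thm}

We add a few remarks on these statements.

\begin{enumerate}
\item In a $\Z$-basis of $\fa$, \eqref{eq:cubic} is a cubic equation in three unknowns with integer coefficients. Over $\bar\Q$ it becomes Cayley's four-nodal cubic, and $\tilde X$ is a log K3 surface. None of the nine lines on the projective cubic is defined over $\Q$, and therefore no conic on it is. We know of no earlier family of log K3 surfaces without conics for which the Brauer--Manin condition has been shown to suffice.
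\item A solution of \eqref{eq:cubic} makes $\fa$ principal in $K(\sqrt d)$ for some $d\in\Q^\times$. When $\fa$ is principal a solution is easy to write down, so the content of Theorem~\ref{t2} concerns ideal classes of order $2$.
\item Conditions (a)--(c) hold for $R^1_{K/k}\G_m$ whenever $K/k$ has odd degree $n+1\geq3$ and Galois closure with group $S_{n+1}$. If $M\not\simeq M^\vee$, then our proof that (2) implies (1) uses neither (d) nor the Brauer group.
\item We make no claim for tori with reducible $2$-torsion, or for the cubic fields excluded in Theorem~\ref{t2}.
\end{enumerate}

The paper is organized as follows. Section~\ref{S2} produces a twist $Y^\chi$ with integral points everywhere locally. In Section~\ref{S3} we construct the Cassels--Tate pairing between the Selmer group of $T^\chi$ and its dual, in a form that relates it to $\Br_1(\tilde X)$. Section~\ref{S4} changes the relative position of these two groups by twisting, in the manner of Mazur and Rubin \cite{MR10}. In Section~\ref{S5} we keep both groups fixed and prescribe the pairing. This adapts to tori a method that Morgan \cite{Mor} devised for abelian varieties, following Smith \cite{Smi} and Harpaz \cite{Har19b}. Theorem~\ref{t1} is proved in Section~\ref{S6}, where Dirichlet's unit theorem supplies the global points. Theorem~\ref{t2} is proved in Section~\ref{S7}. The appendix shows that both of its alternatives occur.

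\subsubsection*{Notation}
We write $\Gamma_F$ for the absolute Galois group of a field $F$, and $\hat T$ for the character module of $T$. The group $\Br_1(\tilde X)$ is the kernel of $\Br(\tilde X)\to\Br(\tilde X_{\bar k})$. We identify $\mu_2$, $\F_2$ and $\frac12\Z/\Z$. Cochains are continuous and normalized. We fix $\F_2$-linear sections of $Z^1\to H^1$ for the $\Gamma_k$-modules $M$ and $M^\vee$, and use one letter for a class and its cocycle. If $M\simeq M^\vee$, the isomorphism is unique by (a); we then identify the two modules and say that $M$ is \emph{self-dual}. For a finite set of places $\Sigma$, let $E_\Sigma/k$ be the largest multiquadratic extension unramified outside $\Sigma$.

\section{Finding a locally soluble twist}\label{S2}

Until the end of Section~\ref{S5} we work in Situation~\ref{sit} with $\alpha\neq0$. We fix a finite set of places $\Sigma$ containing $S$, the places above $2$, and the places where $L$ or $\alpha$ is ramified. We also fix a quadratic character $\chi_v$ of $\Gamma_{k_v}$, possibly trivial, for each $v\in\Sigma$.

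\begin{lemma}\label{lem:galois}
\begin{enumerate}
\item Let $x_1,\dots,x_s\in H^1(k,M)$ be linearly independent, and likewise $\beta_1,\dots,\beta_t\in H^1(k,M^\vee)$. If $M$ is self-dual, assume $t=0$. For every finite abelian extension $E/k$, the evaluation map $\Gamma_{LE}\to M^s\oplus(M^\vee)^t$ is surjective.
\item If $N/k$ is a finite Galois extension containing $L$, then $\Gal(N/k)$ has an element $\sigma_0$ of odd order with $M^{\sigma_0}=0$.
\item If $\fq\notin\Sigma$ and Frobenius at $\fq$ fixes no non-zero vector of $M$, then $H^1(k_\fq,M)=H^1(k_\fq,M^\vee)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The image of $\Gamma_L$ is a submodule of a semisimple $G$-module. If it were proper, it would be killed by a non-zero $G$-map to $M$ or to $M^\vee$. By (a), a non-trivial linear combination of the $x_i$, or of the $\beta_j$, would vanish on $\Gamma_L$. This contradicts (c). Finally, $\Gamma_k$ acts trivially on $\Gamma_L/\Gamma_{LE}$, while the target has no non-zero quotient with trivial action.

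(2) Lift the element of (b) to $\sigma\in\Gal(N/k)$ and take $\sigma_0=\sigma^{2^j}$ with $j$ large. If $M^{\sigma_0}$ were non-zero, $\sigma$ would act on it through a $2$-group and so would fix a non-zero vector.

(3) Neither $M$ nor $M^\vee$ has non-zero invariants over $k_\fq$. Apply local duality and the Euler characteristic formula.
\end{proof}

\begin{lemma}\label{lem:char}
Let $\Sigma'\supset\Sigma$ be finite, let $\eta_v\in H^1(k_v,\F_2)$ for $v\in\Sigma'$, and let $\fq_1,\dots,\fq_s\notin\Sigma'$ be distinct primes. Suppose that
\[
\sum_{v\in\Sigma'}\inv_v(\eta_v\cup c)=\sum_ic(\mathrm{Frob}_{\fq_i})
\quad\text{for all }c\in\Hom(\Gal(E_{\Sigma'}/k),\F_2).
\]
Then some $\eta\in H^1(k,\F_2)$ restricts to the $\eta_v$ and is ramified, outside $\Sigma'$, exactly at the $\fq_i$.
\end{lemma}

\begin{proof}
Consider the characters unramified outside $\Sigma'\cup\{\fq_1,\dots,\fq_s\}$. By the Poitou--Tate sequence \cite[8.6.10]{NSW}, their image in
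\[
\bigoplus_{v\in\Sigma'}H^1(k_v,\F_2)\oplus\bigoplus_iH^1(k_{\fq_i},\F_2)/H^1_{\rm ur}(k_{\fq_i},\F_2)
\]
is the annihilator of the characters unramified outside $\Sigma'$.
\end{proof}

\begin{defin}
A character $\chi\in H^1(k,\F_2)$ is \emph{adapted} if it restricts to $\chi_v$ for all $v\in\Sigma$, and if $\alpha$ is locally trivial at each prime outside $\Sigma$ where $\chi$ is ramified.
\end{defin}

\begin{prop}\label{prop:adapted}
Adapted characters exist.
\end{prop}

\begin{proof}
On the characters of $\Gal(E_\Sigma/k)$, the linear form $c\mapsto\sum_{v\in\Sigma}\inv_v(\chi_v\cup c)$ is evaluation at some $\sigma\in\Gamma_k$. By Lemma~\ref{lem:galois}(1) we may multiply $\sigma$ by an element of $\Gamma_{LE_\Sigma}$ so that $\alpha(\sigma)=0$. Chebotarev's theorem gives a prime $\fq\notin\Sigma$ with Frobenius $\sigma$ in the field cut out by $L$, $E_\Sigma$ and $\alpha$. Then $\alpha$ is trivial at $\fq$, and Lemma~\ref{lem:char} applies.
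\end{proof}

\section{Preliminaries on Selmer groups of tori}\label{S3}

\subsection{Selmer groups and units}
Let $F/k$ be a field extension and $\chi\colon\Gamma_F\to\{\pm1\}$ a character. We write $d_\chi$ for the coboundary operator of the Galois action twisted by $\chi$. For $x\in H^1(k,M)$, the twisted torus and its $2$-covering of class $x$ have points
\[
T^\chi(F)=\{u\in T(\bar F):d_\chi u=0\},\qquad
Y_x^\chi(F)=\{y\in T(\bar F):d_\chi y=x\}.
\]
The covering map is $y\mapsto2y$, and $Y=Y_\alpha^1$. Let $\delta\colon T^\chi(F)\to H^1(F,M)$ be the Kummer map.

For $v\in S$ put $U_v^\chi=T^\chi(k_v)$, and let $r_v$ be the split rank of $T^\chi$ over $k_v$. For $v\notin S$ let $U_v^\chi$ be the maximal compact subgroup of $T^\chi(k_v)$, and put $r_v=0$. Set $W_v^\chi=\delta(U_v^\chi)$. Thus $x$ restricts to an element of $W_v^\chi$ if and only if there is a $y\in Y_x^\chi(k_v)$ with $2y\in U_v^\chi$. If $v\notin\Sigma$ and $\chi$ is unramified at $v$, then $W_v^\chi=H^1_{\rm ur}(k_v,M)$ by Lang's theorem.

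For a global character $\chi$, let $\Sel_\chi\subset H^1(k,M)$ be the finite group defined by the local conditions $W_v^\chi$. Let $\Sel^*_\chi\subset H^1(k,M^\vee)$ be the finite group defined by their annihilators under local duality. Let $U^\chi\subset T^\chi(k)$ be the group of points lying in every $U_v^\chi$.

\begin{lemma}\label{lem:rank}
Put $r=\sum_vr_v$. Then $U^\chi$ is finitely generated of rank $r$, the map $\delta\colon U^\chi/2U^\chi\to\Sel_\chi$ is injective, and $\dim\Sel_\chi-\dim\Sel_\chi^*=r$.
\end{lemma}

\begin{proof}
Dirichlet's theorem for tori \cite{Shy77} says that $U^\chi$ is finitely generated, of rank $r$ minus the split rank of $T^\chi$ over $k$. The latter is $0$ by (a). If $u\in T^\chi(k)$ and $2u\in U^\chi$, then $u\in U^\chi$; this gives the injectivity. Since $M^G=(M^\vee)^G=0$, the Greenberg--Wiles formula \cite[8.7.9]{NSW} reads
\[
\frac{|\Sel_\chi|}{|\Sel_\chi^*|}=\prod_v\frac{|W_v^\chi|}{|H^0(k_v,M)|}=\prod_v\frac{|U_v^\chi/2U_v^\chi|}{|U_v^\chi[2]|}.
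\]
The group $U_v^\chi$ has a subgroup of finite index isomorphic to $\Z^{r_v}\times\Z_p^{n[k_v:\Q_p]}$ if $v\mid p$, and to $\R^{r_v}\times(\R/\Z)^{n[k_v:\R]-r_v}$ if $v\mid\infty$. So the factor at $v$ is $2^{r_v}|2|_v^{-n}$, and we conclude by the product formula.
\end{proof}

\subsection{Some Brauer classes}
The next construction is modelled on the cochain definition of the Cassels--Tate pairing in \cite[I.6.9]{Mil06}; see also \cite{MS}.

\begin{construction}\label{con}
Let $\beta\in H^1(k,M^\vee)$ and $x\in H^1(k,M)$ have zero cup product in $H^2(k,\mu_2)$. Choose $\gamma\in C^1(k,\mu_2)$ with $d\gamma=\beta\cup x$. Lift $\beta$ to $b\in C^1(k,\hat T/4)$. Then $db$ is a cocycle with values in $2\hat T/4\hat T=M^\vee$, and $d_\chi b=db+\chi\cup\beta$ for every $\chi$. Since $H^3(k,\bar k^\times)=0$, there is an $\varepsilon\in C^2(k,\bar k^\times)$ with $d\varepsilon=db\cup x$.

Given $y\in Y_x^\chi(F)$, choose $\tilde y\in T(\bar F)$ with $2\tilde y=y$. Then $d_\chi\tilde y$ is a cocycle with values in $T^\chi[4]$ which lifts $x$. For the pairing $\hat T^\chi/4\times T^\chi[4]\to\mu_4$ we have
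\[
d(b\cup d_\chi\tilde y)=d_\chi b\cup x=db\cup x+\chi\cup\beta\cup x.
\]
Hence, writing $\bar F^\times$ additively, we may define
\begin{equation}\label{eq:A}
A(y)=[\,b\cup d_\chi\tilde y+\chi\cup\gamma-\varepsilon\,]\in\Br(F).
\end{equation}
\end{construction}

A place $v\notin\Sigma$ is \emph{good} for these data if all the chosen cochains are unramified at $v$ and the values of $\varepsilon$ are units above $v$. Almost all places are good.

\begin{lemma}\label{lem:A}
\begin{enumerate}
\item The class $A(y)$ is independent of $\tilde y$. We have $A(-y)=A(y)$, and $A(y+u)=A(y)+\beta\cup\delta(u)$ for $u\in T^\chi(F)$.
\item Let $m\in M$. Then $\psi_m=\gamma+\beta\cup m$ is a character of the group
$\Gamma_m=\{\sigma\in\Gamma_k:x(\sigma)=\sigma m-m\}$. If $\Gamma_F$ maps into $\Gamma_m$, then $m\in Y_x^\chi(F)$ and
\[
A(m)=\chi\cup\psi_m+[\,db\cup m-\varepsilon\,].
\]
\item Let $F=k_v$ with $v$ good. If $\chi$ is unramified and $2y\in U_v^\chi$, then $A(y)=0$. If $\chi$ is ramified and $m$ is as in \textup{(2)}, then $\inv_vA(m)=\psi_m(\mathrm{Frob}_v)$.
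\end{enumerate}
\end{lemma}

\begin{proof}
(1) Adding a half $\tilde u$ of $u$ to $\tilde y$ adds $\beta\cup d_\chi\tilde u$ to the cocycle. Taking $u=0$ gives the independence. Replacing $\tilde y$ by $-\tilde y$ adds $\beta\cup x=d\gamma$.

(2) On $\Gamma_m$ we have $d\psi_m=\beta\cup x+\beta\cup dm=0$. If $2\tilde m=m$, then $b\cup d_\chi\tilde m$ differs by the coboundary of $b\cup\tilde m$ from $d_\chi b\cup m=db\cup m+\chi\cup\beta\cup m$.

(3) An unramified $2$-cocycle whose values are units is trivial in $\Br(k_v)$. This applies to \eqref{eq:A} in the first case, and to $db\cup m-\varepsilon$ in the second.
\end{proof}

The points $\tilde y$ form a Galois \'etale cover of $Y_x^\chi$, so \eqref{eq:A} defines a $2$-cocycle of the fundamental group of $Y_x^\chi$. Thus $A(y)$ is the value at $y$ of a Brauer class, and it does not depend on the embedding $\bar k\to\bar F$. For $x=\alpha$, the points $\tilde y\notin T[4]$ also form a Galois \'etale cover of $X^\circ$. Taking for $\chi$ the character of the double cover $Y\to X$, we obtain a class in $\Br(X^\circ)$ whose value at the image of $y$ is $A(y)$. It lies in $\Br_1(X^\circ)$, because the cocycle vanishes on the geometric fundamental group.

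\begin{prop}\label{prop:brauer}
Suppose that $M$ is self-dual. Then Construction~\ref{con} applies to $\beta=x=\alpha$, with a cochain $\gamma$ for which $\psi_m=0$ for all $m\in M$. The resulting class $\cA$ belongs to $\Br_1(\tilde X)$.
\end{prop}

\begin{proof}
The non-zero invariant bilinear form $e$ on $M$ is unique, hence symmetric. It is alternating, since $m\mapsto e(m,m)$ is an invariant linear form. The quadratic forms with polar form $e$ make up a torsor under $M^\vee$, so by (c) one of them, say $Q$, is $G$-invariant. Put $\gamma=Q\circ\alpha$. Then $d\gamma(\sigma,\tau)=e(\alpha(\sigma),\sigma\alpha(\tau))$, as required. For $\sigma\in\Gamma_m$ we get
\[
\psi_m(\sigma)=Q(\sigma m+m)+e(\sigma m+m,\sigma m)=e(\sigma m,m)+e(m,\sigma m)=0.
\]

Let $F$ be the completion of $k(X)$ along an exceptional divisor of $\tilde X$. The generic point lifts to some $y\in Y^\chi(F)$, which reduces to an element $m\in M$. Reducing the equation $d_\chi y=\alpha$ shows that $\Gamma_F$ maps into $\Gamma_m$. The point $y-m\in T^\chi(F)$ reduces to $0$, so it is divisible by $2$. By Lemma~\ref{lem:A}, $A(y)=A(m)=[db\cup m-\varepsilon]$. This class comes from a number field contained in $F$, so its residue is zero. We conclude by purity.
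\end{proof}

\subsection{The Cassels--Tate pairing}
Let $\beta\in\Sel^*_\chi$ and $x\in\Sel_\chi$. Their cup product is locally zero everywhere, hence zero. Choose $y_v\in Y_x^\chi(k_v)$ with $2y_v\in U_v^\chi$ for each $v$, and put
\[
\langle\beta,x\rangle_\chi=\sum_v\inv_vA(y_v).
\]
The sum is finite by Lemma~\ref{lem:A}(3).

\begin{lemma}\label{lem:pairing}
This defines a bilinear pairing $\Sel^*_\chi\times\Sel_\chi\to\F_2$, which vanishes when $x\in\delta(U^\chi)$.
\end{lemma}

\begin{proof}
Two choices of $y_v$ differ by an element of $U_v^\chi$. Since $\beta$ annihilates $W_v^\chi$, they give the same invariant by Lemma~\ref{lem:A}(1). Changing $\gamma$ or $\varepsilon$ changes $A$ by a class in $\Br(k)$. If $b$ is replaced by $b+c$ with $c\in C^1(k,M^\vee)$, and $\varepsilon$ by $\varepsilon+c\cup x$, then \eqref{eq:A} is unchanged. So the sum is well defined. To see that it is additive in $x$, add the data $(y_v,\gamma,\varepsilon)$. For $\beta$, add the data $(b,\gamma,\varepsilon)$. If $x\in\delta(U^\chi)$, take all the $y_v$ equal to one global point and use the reciprocity law.
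\end{proof}

\section{The dual Selmer group in a family of twists}\label{S4}

\begin{prop}\label{prop:position}
Suppose that $M$ is self-dual. There is an adapted character $\chi$ such that $\Sel^*_\chi\not\subset\Sel_\chi$ or $\Sel^*_\chi\subset\F_2\alpha$.
\end{prop}

\begin{proof}
Suppose that $\Sel^*_\chi\subset\Sel_\chi$ for every adapted $\chi$. By Proposition~\ref{prop:adapted} we may choose an adapted $\chi$ for which $\dim\Sel^*_\chi$ is minimal. Assume that $\Sel^*_\chi$ contains a class $\beta\notin\F_2\alpha$.

Let $\Sigma'$ be the union of $\Sigma$ and the primes where $\chi$ ramifies. Let $N$ be the field cut out by $L$, $E_{\Sigma'}$, $\alpha$ and $\beta$; it contains $\sqrt{-1}$. By (d), some $\sigma\in\Gal(N/L)$ moves $\sqrt{-1}$. By Lemma~\ref{lem:galois}(1) we may arrange that $\alpha(\sigma)=0$ and $\beta(\sigma)\neq0$. Take $\sigma_0$ as in Lemma~\ref{lem:galois}(2), and primes $\fq,\fq'\notin\Sigma'$ with Frobenius elements $\sigma$ and $\sigma\sigma_0$.

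These two elements agree on $E_{\Sigma'}$. Lemma~\ref{lem:char} therefore gives a character $\eta$ which is trivial at all $v\in\Sigma'$ and ramified exactly at $\fq$ and $\fq'$. The class $\alpha$ is trivial at $\fq$, and $H^1(k_{\fq'},M)=0$. So $\chi'=\chi\eta$ is adapted, and $W_v^{\chi'}=W_v^\chi$ for all $v\neq\fq$.

Over $k_\fq$ the torus $T$ is split, and $\chi'$ corresponds to a ramified extension $k_\fq(\sqrt d)$. Thus $U_\fq^{\chi'}$ is the product of $M$ and a $2$-divisible group. The Galois group acts on $T^{\chi'}[4]$ through the quadratic character of $-d$. Hence, inside $H^1(k_\fq,M)=(k_\fq^\times/k_\fq^{\times2})\otimes M$,
\[
W_\fq^{\chi'}=(-d)\otimes M,\qquad (W_\fq^{\chi'})^\perp=d\otimes M.
\]
These subspaces meet in $0$, as $-1$ is not a square in $k_\fq$. Since $\Sel^*_{\chi'}\subset\Sel_{\chi'}$, every class in $\Sel^*_{\chi'}$ is trivial at $\fq$. So $\Sel^*_{\chi'}$ is a subgroup of $\Sel^*_\chi$ not containing $\beta$. This contradicts minimality.
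\end{proof}

\section{Variation of the Cassels--Tate pairing}\label{S5}

Let $\chi$ be adapted. If $M$ is self-dual, put $V=\Sel^*_\chi+\Sel_\chi\subset H^1(k,M)$. Otherwise put $V=\Sel^*_\chi\oplus\Sel_\chi$. The following is the toric analogue of the main technical result of \cite{Mor}.

\begin{prop}\label{prop:variation}
For every alternating form $\omega$ on $V$ there is an adapted character $\chi'$ with $\Sel_{\chi'}=\Sel_\chi$ and $\Sel^*_{\chi'}=\Sel^*_\chi$, such that
\[
\langle\beta,x\rangle_{\chi'}=\langle\beta,x\rangle_\chi+\omega(\beta,x)
\quad\text{for all }\beta\in\Sel^*_\chi,\ x\in\Sel_\chi.
\]
\end{prop}

\begin{proof}
For each of the finitely many pairs $(\beta,x)$, fix cochains as in Construction~\ref{con}. For $\rho,\rho'\in\Gamma_L$, the equation $d\gamma=\beta\cup x$ reads
\[
\gamma(\rho\rho')=\gamma(\rho)+\gamma(\rho')+\beta(\rho)\cdot x(\rho').
\]
Both $\beta$ and $x$ vanish on the commutator subgroup of $\Gamma_L$. So $\gamma$ is additive there, and
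\begin{equation}\label{eq:comm}
\gamma([\rho,\rho'])=\beta(\rho)\cdot x(\rho')+\beta(\rho')\cdot x(\rho).
\end{equation}

Choose a basis $(v_i)$ of $V$, compatible with the direct sum if $M$ is not self-dual. Let $i\neq j$, where in the latter case $v_i\in\Sel^*_\chi$ and $v_j\in\Sel_\chi$. By Lemma~\ref{lem:galois}(1), there are $\rho$ and $\rho'$ such that $v_l(\rho)=0$ for $l\neq i$, $v_l(\rho')=0$ for $l\neq j$, and $v_i(\rho)\cdot v_j(\rho')=1$. In coordinates, \eqref{eq:comm} then equals $\beta_ix_j+\beta_jx_i$. These expressions span the restrictions of alternating forms to $\Sel^*_\chi\times\Sel_\chi$. Hence there is a product $\tau$ of commutators in $\Gamma_L$ such that, for every pair $(\beta,x)$, the corresponding cochain satisfies $\gamma(\tau)=\omega(\beta,x)$.

Let $\Sigma'\supset\Sigma$ be a finite set outside which $\chi$ is unramified and every place is good for all our data. Let $N/k$ be a finite Galois extension containing $LE_{\Sigma'}$, through which all the cochains factor. Take $\sigma_0\in\Gal(N/k)$ as in Lemma~\ref{lem:galois}(2), and a prime $\fq\notin\Sigma'$, unramified in $N$, with Frobenius $\sigma_0\tau$. This element is trivial on $E_{\Sigma'}$. By Lemma~\ref{lem:char}, there is a character $\eta$ trivial at all $v\in\Sigma'$ and ramified exactly at $\fq$. Put $\chi'=\chi\eta$. Lemma~\ref{lem:galois}(3) shows that $\chi'$ is adapted and that both Selmer groups are unchanged.

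Fix $(\beta,x)$. As $\sigma_0-1$ is invertible on $M$, we have $x(\sigma_0)=\sigma_0m-m$ for some $m\in M$. Then $\psi_m$ is defined at both $\sigma_0$ and $\tau$. We have $\psi_m(\sigma_0)=0$ because $\sigma_0$ has odd order, and $\psi_m(\tau)=\gamma(\tau)$. The local terms of the two pairings agree at the places of $\Sigma'$. By Lemma~\ref{lem:A}(3), all the other terms vanish, except for the term of $\langle\beta,x\rangle_{\chi'}$ at $\fq$. That term is $\psi_m(\sigma_0\tau)=\omega(\beta,x)$.
\end{proof}

\section{Proof of Theorem~\ref{t1}}\label{S6}

\begin{lemma}\label{lem:linear}
Let $V_1,V_2$ be subspaces of a finite $\F_2$-vector space $V$ with $\dim V_1<\dim V_2$, and let $0\neq\alpha\in V_2$. Assume that $V_1\not\subset V_2$ or $V_1\subset\F_2\alpha$. Let $p\colon V_1\times V_2\to\F_2$ be bilinear, with $p(\alpha,\alpha)=0$ if $\alpha\in V_1$. Then there is an alternating form $\omega$ on $V$ such that $p'=p+\omega$ has trivial kernel in $V_1$ and $p'(V_1,\alpha)=0$.
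\end{lemma}

\begin{proof}
Put $W=V_1\cap V_2$. A pairing $p'$ is of the form $p+\omega$ as soon as $p'(w,w)=p(w,w)$ for all $w\in W$. In a basis of $W$, this prescribes the diagonal entries and the sums $p'(w,w')+p'(w',w)$, and nothing else.

Let $w_1,\dots,w_t$ be a basis of a complement to $W\cap\F_2\alpha$ in $W$. If $t>0$, our assumption provides a vector $w_{t+1}\in V_1\smallsetminus V_2$. We may impose $p'(V_1,\alpha)=0$ and, for $1\leq i\leq t$,
\[
p'(w_{i+1},w_i)=1,\qquad p'(w_j,w_i)=0\quad(i+1<j\leq t+1).
\]
The $t$ linear forms $p'(-,w_i)$ on $V_1$ are then independent. Extending $\alpha,w_1,\dots,w_t$ to a basis of $V_2$ takes at least $\dim V_1-t$ further vectors. The linear forms attached to these vectors are unconstrained. Choose them so that all the forms together span the dual of $V_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Assume (1). An $S$-integral point of $X^\circ$ is orthogonal to $\Br_1(\tilde X)$, and it lifts to some $y\in Y^\chi(k)$ with $2y\in U^\chi$. If it is unbounded at no $v\in S$, then $U^\chi$ is finite by Lemma~\ref{lem:rank}. In that case $2y$ is a torsion point of $T$ of degree at most $2$ over $k$. There are only finitely many such points, so (2) holds.

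Assume (2), and let $\chi_v$ be the character of the twist to which $P_v$ lifts. It suffices to find $\chi$ with $r\geq1$ and $\alpha\in\delta(U^\chi)$. Indeed, there is then a point $y\in Y^\chi(k)$ with $2y\in U^\chi$. By (a), the torus $T^\chi$ has no non-trivial proper subtorus over $k$, so the infinite group $U^\chi$ is Zariski dense in it. The image of $y+U^\chi$ is a dense set of $S$-integral points of $X$. If $\alpha=0$, any $\chi$ that restricts to $\chi_v$ for $v\in S$ will do. So let $\alpha\neq0$.

Choose $\Sigma$ as in Section~\ref{S2}. If $M$ is self-dual, enlarge $\Sigma$ so that every $v\notin\Sigma$ is good for the data defining $\cA$ and satisfies $\cA(P_v)=0$. Let $\chi$ be adapted; in the self-dual case, take it as in Proposition~\ref{prop:position}. Since some $P_v$ is unbounded, $r\geq1$.

We now choose points $y_v\in Y^\chi(k_v)$ with $2y_v\in U_v^\chi$. For $v\in\Sigma$, take a lift of $P_v$. For $v\notin\Sigma$ with $\chi$ unramified, such a point exists because $\alpha$ is unramified. At the remaining places $\alpha$ is trivial, and we take $y_v\in M$. Hence $\alpha\in\Sel_\chi$. If $M$ is self-dual and $\alpha\in\Sel^*_\chi$, then Lemma~\ref{lem:A}(3) and Proposition~\ref{prop:brauer} give
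\[
\langle\alpha,\alpha\rangle_\chi=\sum_{v\in\Sigma}\inv_v\cA(P_v)=\sum_v\inv_v\cA(P_v)=0.
\]

Thus Lemma~\ref{lem:linear} applies to $V_1=\Sel^*_\chi$ and $V_2=\Sel_\chi$. (If $M$ is not self-dual, then $V_1\cap V_2=0$, so the hypothesis on $V_1$ is automatic.) By Proposition~\ref{prop:variation}, we may change $\chi$ so that the pairing has trivial kernel in $\Sel^*_\chi$, while its kernel in $\Sel_\chi$ contains $\alpha$. By Lemma~\ref{lem:rank}, the latter kernel has dimension $r$. By Lemma~\ref{lem:pairing} it contains $\delta(U^\chi)$, which has dimension at least $r$. So it equals $\delta(U^\chi)$, and $\alpha\in\delta(U^\chi)$.
\end{proof}

\section{Proof of Theorem~\ref{t2}}\label{S7}

Take $k=\Q$, $S=\{\infty\}$ and $T=R^1_{K/\Q}\G_m$, now written multiplicatively. Conditions (a)--(c) hold for the two-dimensional representation of $G=S_3$, and (d) holds because $-D_K$ is not a square. Put $\nu=\Nm(\fa)$, so that $\Nm(\alpha)=\nu^2$. We view $\alpha$ as a non-zero element of
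\[
H^1(\Q,M)=\ker(\Nm\colon K^\times/K^{\times2}\to\Q^\times/\Q^{\times2}).
\]
The torsor $Y$ is given by $\Nm(w)=\nu$, with covering map $w\mapsto w^2/\alpha$ and involution $w\mapsto\alpha/w$.

Choose square roots of the conjugates $\alpha_i$ with product $\nu$. Put $u_i=w_i/\sqrt{\alpha_i}$ and $c_i=u_i+u_i^{-1}$. Since $u_1u_2u_3=1$, the ring of invariants of $\iota$ is generated by the $c_i$, with the single relation
\begin{equation}\label{eq:cayley}
c_1^2+c_2^2+c_3^2-c_1c_2c_3=4.
\end{equation}
So $z=w+\alpha/w$ identifies $X$ with the surface \eqref{eq:cubic}. A point is integral at $p$ if and only if the $c_i$ are integral, that is, $z\in\fa\otimes\Z_p$.

Let $a_0$ generate $\fa\otimes\Z_p$. Then $a_p=\nu a_0^3/(\alpha\Nm(a_0))$ is a generator of norm $\nu$, and hence an integral point of $Y$. Also $Y(\R)$ is non-empty and non-compact. This proves local solubility, and shows that $X^\circ$ has an integral adelic point which is unbounded at $\infty$.

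\subsection{The algebraic Brauer group}
Define
\[
P=\Nm(z)/\nu,\qquad D=\Nm(4-z^2/\alpha),\qquad \cB=(D,2P)+\Cor_{K/\Q}(\alpha,z).
\]
We compute with $\cB$ at points where the entries of all symbols are non-zero. For values at local points this suffices, by continuity.

\begin{lemma}\label{lem:B}
Let $F$ be a field of characteristic $0$ and let $z\in X(F)$.
\begin{enumerate}
\item If $\alpha$ is a square in $K\otimes F$, then $\cB(z)=0$.
\item Suppose that $F$ is complete for a discrete valuation with residue characteristic different from $2$, and that $K\otimes F$ is unramified. Let $a\in(K\otimes F)^\times$ be such that $\Nm(a)/\nu$ is a square, $\alpha/a^2$ is a unit and $z/a$ is integral. Then $\cB(z)-\Cor(\alpha,a)$ has zero residue.
\end{enumerate}
\end{lemma}

\begin{proof}
From \eqref{eq:cayley} we get $(4-c_2^2)(4-c_3^2)=(P-2c_1^2)^2/c_1^2$. As $c_1^2$ is a conjugate of $z^2/\alpha$, it follows that $D\equiv\alpha(4-z^2/\alpha)$ modulo squares in $K\otimes F$. If $\Nm(a)/\nu$ is a square, then $2P\equiv\Nm(2z/a)$. The projection formula and $\Cor(\alpha,2)=0$ give
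\begin{equation}\label{eq:B}
\cB(z)=\Cor(\alpha,a)+\Cor(4-z^2/\alpha,\,2z/a).
\end{equation}

(1) Choose $a$ with $a^2=\alpha$ and $\Nm(a)=\nu$, and put $c=z/a$. The symbols $(4-2c,2c)$ and $(4+2c,-2c)$ vanish, since their entries add up to $4$. Hence $(4-c^2,2c)=(2+c,-1)$. Its corestriction vanishes, because $\Nm(2+c)=(2+\Tr c)^2$ by \eqref{eq:cayley}.

(2) Suppose that $D$ has even valuation. In each factor of $K\otimes F$, the element $4-z^2/\alpha$ has even valuation, and either it is a square or $2z/a$ is a unit. Now use \eqref{eq:B}. Suppose instead that $D$ has odd valuation. Then $z^2/\alpha$ reduces to $4$ in each factor. So $z/a$ is a unit, and $P=\Tr(z^2/\alpha)-4$ reduces to $8$. Thus $2P$ is a square, and $\cB(z)-\Cor(\alpha,a)=\Cor(\alpha,z/a)$ has zero residue.
\end{proof}

\begin{prop}\label{prop:generator}
The group $\Br_1(\tilde X)/\Br(\Q)$ has order $2$ and is generated by $\cB$.
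\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:B}(2), with $a=\nu$, to the completions of $\Q(X)$ along the prime divisors of $\tilde X$. By purity $\cB\in\Br(\tilde X)$, and $\cB$ is algebraic by Lemma~\ref{lem:B}(1). The divisor at infinity of the cubic has function field $K(t)$. Along it, $c_1$ is a unit with non-constant reduction, while $c_2$ and $c_3$ have simple poles. So $D$ and $P$ have even valuation there, and the residue of $\cB$ is $\Nm(\alpha)/\alpha$. This is not a square, so $\cB$ is not constant.

The invertible functions on $\tilde X_{\bar\Q}$ are constant, so $\Br_1(\tilde X)/\Br(\Q)$ embeds in $H^1(\Q,\Pic\tilde X_{\bar\Q})$. Let $\tilde Y$ be the blow-up of $Y_{\bar\Q}=T_{\bar\Q}$ in the four fixed points, with exceptional curves $E_m$ for $m\in M$. Then $\Pic\tilde Y=\bigoplus\Z E_m$. A line bundle on $\tilde X_{\bar\Q}$ is the same as an $\iota$-linearized line bundle on $\tilde Y$ with trivial action along each $E_m$. Up to isomorphism, the linearizations of the trivial bundle are given by $\pm\lambda$ with $\lambda\in\hat T/2$, and they act along $E_m$ by $\pm\lambda(m)$.

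Hence $\Pic\tilde X_{\bar\Q}$ is the group of divisors $\sum n_mE_m$ such that $m\mapsto n_m\bmod2$ is an affine function. Equivalently, $\sum n_m$ is even. By Lemma~\ref{lem:galois}(1), $\Gamma_\Q$ permutes the $E_m$ transitively. The exact sequence $0\to\Pic\tilde X_{\bar\Q}\to\Z^4\to\Z/2\to0$ now gives $H^1(\Q,\Pic\tilde X_{\bar\Q})=\Z/2$.
\end{proof}

\subsection{Local invariants}

\begin{lemma}\label{lem:two}
Let $v$ be $\infty$ or a prime dividing $2D_K$, and suppose that $\alpha$ is not a square in $K\otimes\Q_v$. Then $\inv_v\cB$ takes both values $0$ and $\frac12$ on the integral points of $X^\circ(\Q_v)$ if $v$ is finite, and on the unbounded points if $v=\infty$.
\end{lemma}

\begin{proof}
First let $v=p$ be odd. The element $\alpha/a_p^2$ is a unit of norm $1$. If $p$ were totally ramified, this unit would be a square. So $K\otimes\Q_p=\Q_p\times\Q_p(\sqrt\pi)$ for a uniformizer $\pi$ of $\Q_p$, and the first component of $\alpha$ is a square. We can therefore choose a generator $a$ of $\fa\otimes\Z_p$ and a non-square $u\in\Z_p^\times$ with $\alpha=a^2(1,u)$ and $\nu=u\Nm(a)$.

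Consider the two integral points $z=a(z_1,z_2)$ given by
\[
(z_1,z_2)=(t-2,\,p),\ \ t=p^2/u,\qquad\text{and}\qquad(z_1,z_2)=(2-t,\,\sqrt\pi),\ \ t=\pi/u.
\]
Both satisfy \eqref{eq:cubic}, with $P=t(t-2)$ and $D=t(4-t)^3$. Since $t(4-t)+2P=t^2$, we have $(D,2P)=0$. So $\cB(z)=\Cor(\alpha,a)+(u,\Nm z_2)$. The last symbol is $(u,p^2)=0$ at the first point, and $(u,-\pi)\neq0$ at the second.

Now let $v\in\{2,\infty\}$. By Proposition~\ref{prop:generator}, it is enough to show that $\inv_v\cA$ is non-constant on the points in question. By Lemma~\ref{lem:A}(1), it is enough to find a local character $\chi$, trivial if $v=\infty$, such that $\alpha$ lies in $W_v^\chi$ but not in its annihilator.

Let $\chi$ correspond to $d\in\Q_v^\times$. For $\fp\mid v$, define $W_\fp\subset K_\fp^\times/K_\fp^{\times2}$ as follows. If $d$ is not a square in $K_\fp$, it is the group of norms from $K_\fp(\sqrt d)$. If $d$ is a square, it is the group of units when $v=2$, and the whole group when $v=\infty$. Then $\prod W_\fp$ is the local condition for the twist of $R_{K/\Q}\G_m$ by $\chi$. The map $t\mapsto t^3/\Nm(t)$ shows that $W_v^\chi$ is the kernel of the norm on $\prod W_\fp$, and also its image under $x\mapsto x\Nm(x)$. The local pairing is the sum of the Hilbert symbols, and $\alpha$ is orthogonal to $\Q_v^\times$. So we need $\alpha\in W_\fp$ for all $\fp$, and $\alpha\notin W_\fp^\perp$ for some $\fp$.

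If $v=\infty$, or if some $K_\fp(\sqrt\alpha)/K_\fp$ is ramified, take $d=1$. Otherwise $v=2$, and $\alpha$ is an unramified class at every $\fp\mid2$. Let $I$ be the non-empty set of primes $\fp\mid 2$ at which $\alpha$ is not a square. It suffices that $d$ have even valuation at each $\fp\in I$, and that $K_\fp(\sqrt d)/K_\fp$ be ramified for some $\fp\in I$. If some $\fp\in I$ has odd ramification index over $\Q$, take $d=-1$. If not, then $I=\{\fp\}$ with $K_\fp/\Q_2$ ramified quadratic. The image of $\Q_2^\times$ in $K_\fp^\times/K_\fp^{\times2}$ then has order $4$ and consists of classes of even valuation. Only two classes are unramified, so a suitable $d$ exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
If (i) fails, Lemma~\ref{lem:two} lets us modify our adelic point at one place so that it becomes orthogonal to $\cB$. The solutions are then Zariski dense by Proposition~\ref{prop:generator} and Theorem~\ref{t1}.

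Suppose that (i) holds. By Lemma~\ref{lem:B}, on any integral adelic point $\inv_v\cB$ vanishes for $v=\infty$ and for $v\mid2D_K$. At each other prime $p$ it equals
\[
\inv_p\Cor(\alpha,a_p)=\tfrac12\sum_{\fp}\operatorname{ord}_\fp(\fa),
\]
where $\fp$ runs over the primes above $p$ that are inert in $K(\sqrt\alpha)$. The sum of all the invariants is thus the Artin symbol of $\fa$. If this symbol is trivial, the solutions are again Zariski dense. If it is not, then $X^\circ$ has no integral point, by the reciprocity law. The four singular points are not rational, so \eqref{eq:cubic} has no solution in $\fa$.
\end{proof}

\appendix
\section{Both alternatives in Theorem~\ref{t2} occur}

Let $K=\Q(\alpha)$, where $\alpha$ is a root of
\[
g(x)=x^3-22x^2+29x-9.
\]
This polynomial is irreducible modulo $2$, and its discriminant is the prime $27329$. As $0$ is a simple root of $g$ modulo $3$, we have $(\alpha)=\fa^2$, where $\fa=(3,\alpha)$ has norm $3$.

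We check condition (i). The signs $g(0)<0<g(2/3)$ and $g(1)=-1$ show that $\alpha$ is totally positive. We have $\alpha(\alpha-11)^2=1+4(2+23\alpha)$, and $2+23\alpha$ has even trace, so $\alpha$ is a square in the unramified field $K\otimes\Q_2$. Modulo $27329$, the polynomial $g$ has the double root $\rho=557/794$ and the simple root $9/\rho^2$. By quadratic reciprocity $2$, $397$ and $557$ are squares modulo $27329$, and hence so are both roots.

Finally, $9/\alpha=\alpha^2-22\alpha+29\equiv2\pmod\fa$, so $\fa$ is inert in $K(\sqrt\alpha)$ and (ii) holds. Therefore \eqref{eq:cubic} violates the integral Hasse principle for the pair $(\fa,\alpha)$. In particular, $\fa$ is not principal.

On the other hand, $\alpha-1$ is a unit of norm $1$ with two negative conjugates. So $\alpha'=\alpha(\alpha-1)$ is another generator of $\fa^2$, and (i) fails for it. For the pair $(\fa,\alpha')$, the solutions of \eqref{eq:cubic} are Zariski dense.

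\begin{thebibliography}{CTWX20}

\bibitem[CTWX20]{CTWX20} J.-L. Colliot-Th\'el\`ene, D. Wei and F. Xu, \emph{Brauer--Manin obstruction for Markoff surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020).

\bibitem[CTW12]{CTW12} J.-L. Colliot-Th\'el\`ene and O. Wittenberg, \emph{Groupe de Brauer et points entiers de deux familles de surfaces cubiques affines}, Amer. J. Math. \textbf{134} (2012).

\bibitem[CTX09]{CTX09} J.-L. Colliot-Th\'el\`ene and F. Xu, \emph{Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compos. Math. \textbf{145} (2009).

\bibitem[GS22]{GS22} A. Ghosh and P. Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. \textbf{229} (2022).

\bibitem[Har08]{Har08} D. Harari, \emph{Le d\'efaut d'approximation forte pour les groupes alg\'ebriques commutatifs}, Algebra Number Theory \textbf{2} (2008).

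\bibitem[Har17]{Har17} Y. Harpaz, \emph{Geometry and arithmetic of certain log K3 surfaces}, Ann. Inst. Fourier \textbf{67} (2017), 2167--2200.

\bibitem[Har19a]{Har19a} Y. Harpaz, \emph{Integral points on conic log K3 surfaces}, J. Eur. Math. Soc. \textbf{21} (2019), 627--664.

\bibitem[Har19b]{Har19b} Y. Harpaz, \emph{Second descent and rational points on Kummer varieties}, Proc. Lond. Math. Soc. \textbf{118} (2019).

\bibitem[HS16]{HS16} Y. Harpaz and A. N. Skorobogatov, \emph{Hasse principle for Kummer varieties}, Algebra Number Theory \textbf{10} (2016).

\bibitem[LM21]{LM21} D. Loughran and V. Mitankin, \emph{Integral Hasse principle and strong approximation for Markoff surfaces}, Int. Math. Res. Not. (2021).

\bibitem[LMU]{LMU} J. Lyczak, V. Mitankin and H. Uppal, \emph{Cubic surfaces failing the integral Hasse principle}, arXiv:2311.10008.

\bibitem[MR10]{MR10} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010).

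\bibitem[Mil06]{Mil06} J. S. Milne, \emph{Arithmetic duality theorems}, 2nd ed., 2006.

\bibitem[Mor]{Mor} A. Morgan, \emph{Hasse principle for Kummer varieties in the case of generic $2$-torsion}, arXiv:2309.02374.

\bibitem[MS]{MS} A. Morgan and A. Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, arXiv:2103.08530.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[Shy77]{Shy77} J.-M. Shyr, \emph{A generalization of Dirichlet's unit theorem}, J. Number Theory \textbf{9} (1977).

\bibitem[SSD05]{SSD05} A. N. Skorobogatov and P. Swinnerton-Dyer, \emph{$2$-descent on elliptic curves and rational points on certain Kummer surfaces}, Adv. Math. \textbf{198} (2005).

\bibitem[Smi]{Smi} A. Smith, \emph{Governing fields and statistics for $4$-Selmer groups and $8$-class groups}, arXiv:1607.07860.

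\bibitem[Upp]{Upp} H. Uppal, \emph{Integral points on affine surfaces fibered over $\mathbb A^1$}, arXiv:2307.06638.

\end{thebibliography}
\end{document}
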